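# The Erdős–Falconer distance conjecture over prime fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every subset of $\mathbb F_p^{2m}$ of size much larger than $p^m\log^2p$ determines $(1-o(1))p$ distances. This settles the Erdős–Falconer conjecture over prime fields. It follows from an asymptotic form of the Guth–Katz theorem: for an anisotropic quadratic form, any $N$ points of $\mathbb F_p^2$ determine $N^4/p+O(N^3\log N)$ pairs of congruent segments, with no restriction on $N$.

## 1. Introduction

Throughout, $p$ is an odd prime and $k=\overline{\mathbb F}_p$. Varieties are taken over $k$. Implied constants are absolute unless indicated. For a nondegenerate quadratic form $Q$ on $\mathbb F_p^d$ and $E\subset\mathbb F_p^d$, put $\Delta(E)=\{Q(a-b):a,b\in E\}$.

### Previous results

Bourgain, Katz and Tao [BKT] introduced the finite field distance problem. For $Q=x^2+y^2$ and $p\equiv3\pmod 4$, they proved $|\Delta(P)|\gg|P|^{1/2+\varepsilon(\alpha)}$ when $|P|=p^\alpha$ and $0<\alpha<2$. Iosevich and Rudnev [IR] showed that $|E|\ge Cp^{(d+1)/2}$ forces $|\Delta(E)|\gg p$. This exponent is sharp in odd dimensions [HIKR]. In even dimension $d=2m$, the *Erdős–Falconer conjecture* over prime fields asserts that
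$$|E|\ge p^{m+\varepsilon}\quad\Longrightarrow\quad|\Delta(E)|\gg_\varepsilon p .$$

In the plane, the exponent $4/3$ was obtained in [CEHIK, BHIR], and $5/4$ by Murphy, Petridis, Pham, Rudnev and Stevens [MPPRS]. Pham, Shen and Xue [PSX] reduced all even dimensions to the plane and obtained $m+1/4$. To my knowledge this was the best exponent known to give a positive proportion of the distances.

Recently Lewko [Le], and independently Miao and Xie [MX], proved the sharp Szemerédi–Trotter theorem over $\mathbb F_p$. Building on this, Pham, Shen, Tran and Xue [PSTX] proved the Guth–Katz rich-point bound for fewer than $p^2/6$ lines in three-space. They deduced $|\Delta(P)|\gg|P|/\log (2|P|)$ for anisotropic planes and $|P|\le p$. For $|E|>p^m$ they came within a logarithmic factor of the conjecture:
$$|\Delta(E)|\gg\min\Big\{\frac p{L_E},\frac{|E|}{p^{m-1}L_E^2}\Big\},\qquad L_E=\log\Big(2+\frac{p^{m+1}}{|E|}\Big).$$
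For $p^{m+\varepsilon}\le|E|\le p^{m+1/4}$ this gives on the order of $p/\log p$ distances.

### New results

We prove the conjecture, with almost all distances in place of a positive proportion. A form in $2m$ variables is *split* if it vanishes on an $m$-dimensional subspace of $\mathbb F_p^{2m}$.

**Theorem 1.** *For every nondegenerate $Q$ on $\mathbb F_p^{2m}$ and every nonempty $E\subset\mathbb F_p^{2m}$,*
$$|\mathbb F_p\setminus\Delta(E)|\ll\frac{p^{m+1}\log^2p}{|E|}.$$
*If $Q$ is not split, $\log^2p$ can be replaced by $\log p$.*

Some unbounded factor is necessary, because of lattice examples [BHIR]. Theorem 1 comes from an equidistribution statement in the plane. A line is *isotropic* if $Q$ vanishes on its direction.

**Theorem 2.** *Let $Q$ be nondegenerate on $\mathbb F_p^2$. Let $P$ be a set of $N\ge2$ points with at most $\sqrt N$ on each isotropic line; this is automatic if $Q$ is not split. Put $\nu(s)=\#\{(a,b)\in P^2:Q(a-b)=s\}$. Then*
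$$\sum_{s\in\mathbb F_p}\Big(\nu(s)-\frac{N^2}p\Big)^2\ll N^3\log N .$$

Equivalently, $\sum\nu(s)^2=N^4/p+O(N^3\log N)$. The range $N\le p$ is essentially in [PSTX]. The new range is $N>p$, where the standard Fourier bound for anisotropic forms is $O(pN^{5/2})$.

The error term is sharp up to the logarithm for large sets too. Take $Q=x^2+y^2$, $p\equiv 3\pmod4$ and $P=\{1,\dots,h\}\times\mathbb F_p$ with $h\le p/10$. The sum equals $p^2(pS-h^4)\gg N^3$, where $S\ge 2h^3/3$ counts solutions of $a-a'=\pm(b-b')$ in $\{1,\dots,h\}$.

Theorem 2 follows from a theorem about lines. Use coordinates $(t,y)\in k\times k^2$, and identify $(u,w)\in k^2\times k^2$ with the line $y=w+tu$. For a set $L$ of such lines, let $r(x)$ be the number passing through $x$. With $p$-th powers taken coordinatewise, put
$$\mathcal D=\{(u,w)\in k^4:\det(u^p-u,\;w^p-w)=0\}\supset\mathbb F_p^4.$$
These are the lines that are coplanar with their Frobenius conjugates.

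**Theorem 3.** *Let $L\subset\mathbb F_p^4$, $N=|L|^{1/2}\ge p$ and $A\ge1$. Suppose that*
$$|L\cap\Sigma|\le AN\deg\Sigma\quad\text{for every irreducible surface }\Sigma\subset\mathcal D.\tag{H}$$
*Then*
$$\sum_{x\in\mathbb F_p^3}\Big(r(x)-\frac{|L|}{p^2}\Big)^2\ll_A N^3\log N .$$

A bound on the number of coplanar lines would not suffice. Consider the tangent lines to a smooth quadric $\{q=0\}$ on which $q$ takes only square values, as in [BD]. There are about $p^3/2$ of them, with $O(p)$ in any plane, and they miss about half of space.

### Method and sources

Section 2 handles points where $r(x)$ is much larger than its mean. It uses polynomials in position and slope, following Lewko [Le]. Two slope variables and a Wronskian also appear in [PSTX]. Our new tool is Lemma 6, which produces transversal equations of low degree by taking Frobenius roots, an operation from the theory of test ideals [BMS].

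Sections 3 and 4 handle points where $r(x)$ is at most a constant times its mean. The new tool there is Proposition 8, a structure theorem for rational lines on surfaces of any degree. It starts from the Frobenius tangency idea of Stöhr and Voloch [SV], and we combine it with the method of multiplicities [DKSS].

We use standard forms of Bézout's theorem [Fu], and the fact that an affine surface of degree $\delta$ has at most $\delta p^2$ rational points. "Rational" always means defined over $\mathbb F_p$. We also quote two results.

* **Kollár** [Ko, Corollary 40]. Suppose that $n$ rational lines in $\mathbb P^3$ have at most $c\sqrt n$ in any plane and at most $2c\sqrt n$ in any quadric. Then $O_c(n^{3/2})$ points lie on two or more of them. We use this only for $N<p$.
* **Lewko** [Le, Theorem 1]. Any $a$ points and $b$ lines in $\mathbb F_p^2$ have at most $3(ab)^{2/3}+a+b+ab/p$ incidences. We use this only for split forms in Theorem 1.

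## 2. Rich points

**Proposition 4.** *There is an absolute constant $C_0$ with the following property. Let $L\subset k^4$ be a set of $n\le B^2$ lines. Suppose that every plane contains at most $B$ of them, and that every irreducible hypersurface in $k^4$ of degree $\delta<2p$ contains at most $p\delta B$ elements of $L$. Then*
$$\sum_{x:\ r(x)\ge\rho}r(x)\ll\frac{nB}\rho\qquad\text{whenever}\quad C_0\Big(1+\frac{B^2}{p^2}\Big)\le\rho\le B .$$

### 2.1 Notation

Let $R=k[t,y,u]=k[t,u,w]$, where $w=y-tu$. Let $R(d,e)$ consist of the polynomials which, written in $t,y,u$, have degree at most $d$ in $(t,y)$ and at most $e$ in $u$. It has dimension $\binom{d+3}3\binom{e+2}2$.

For a line $\ell=(u_\ell,w_\ell)$, let $f|_\ell\in k[t]$ be obtained by setting $u=u_\ell$ and $w=w_\ell$. The condition $f|_\ell=0$ imposes at most $d+1$ linear conditions on $R(d,e)$. Let $I(L)$ be the ideal of those $f$ with $f|_\ell=0$ for all $\ell\in L$.

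Partial derivatives on $R$ are taken in the coordinates $(t,z)$, where $z=(u_1,u_2,w_1,w_2)$. Each $\partial/\partial z_i$ preserves $R(d,e)$, and $\partial_t$ maps $R(d,e)$ into $R(d-1,e+1)$. The *gradient of $f$ at $\ell$* is $(\partial f/\partial z)|_\ell\in k(t)^4$.

A *complex* is an irreducible polynomial $\Phi\in k[u,w]$. A line is *regular* on $\Phi$ if $\Phi$ vanishes there and its gradient does not. Let $\gamma(\Phi)$ be the degree in $u$ of $\Phi(u,y-tu)$. Then
$$1\le\deg\Phi\le2\gamma(\Phi).\tag{1}$$
Indeed, suppose $\delta=\deg\Phi>\gamma=\gamma(\Phi)$. The top homogeneous part of $\Phi$ has multiplicity at least $\delta-\gamma$ along each plane $w=-t_0u$. These planes are dense in the quadric $\det(u,w)=0$. So $\det(u,w)^{\delta-\gamma}$ divides that part, and $2(\delta-\gamma)\le\delta$.

For $f=(f_1,f_2)\in R^2$ and a new variable $\tau$, put
$$J_f=\det\Big(\frac{\partial f}{\partial u}-\tau\frac{\partial f}{\partial w}\Big)\in R[\tau].$$

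### 2.2 Dependent points on a line

Call $\ell\in L$ *$j$-dependent at $x\in\ell$* if every polynomial in $u$ of degree at most $j$ that vanishes at the slopes of the other lines of $L$ through $x$ also vanishes at $u_\ell$.

**Lemma 5.** *Let $2d<p$, $e\ge1$, $f_1,f_2\in I(L)\cap R(d,e)$ and $\ell\in L$. If $J_f|_\ell\ne0$, then $\ell$ is $3e$-dependent at no more than $2+6d/e$ points.*

*Proof.* Write $J(t,\tau)=J_f|_\ell$. It has degree at most $2d$ in $t$ and at most $2$ in $\tau$. Suppose that $\ell$ is $3e$-dependent at $x=(t_0,y_0)$. Substitute $t=t_0+h$ and $y=y_0+hu$ in $f_i$, so that $w=y_0-t_0u$. The result $\varphi_i(h,u)$ has $h^j$-coefficient of degree at most $e+j$. It vanishes identically in $h$ whenever $u$ is the slope of a line of $L$ through $x$.

Write $\varphi=\Psi(h,u)(u-u_\ell)$, where $\Psi$ is a $2\times2$ matrix whose $h^j$-coefficient has degree at most $e+j-1$. Then $\det\Psi$ vanishes at the other slopes through $x$, and its $h^j$-coefficient has degree at most $2e+j-2$. By dependence, this coefficient vanishes at $u_\ell$ for $j\le e+2$. Since $\Psi(h,u_\ell)$ is the Jacobian matrix of $\varphi$ in $u$, we obtain
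$$(t-t_0)^{e+3}\mid J(t,t_0).$$

The coefficients of $J$ as a polynomial in $\tau$ span a nonzero subspace of $k[t]$ of dimension at most three. Choose a basis with distinct degrees. These degrees are less than $p$, so the Wronskian of the basis is nonzero: its leading coefficient is a nonzero multiple of their Vandermonde determinant. Its degree is at most $6d$.

If $J(t,t_0)\ne0$, the Wronskian vanishes to order at least $e+1$ at $t_0$. There are at most two $t_0$ with $J(t,t_0)=0$. ∎

### 2.3 Transversal equations

Fix $d,e\ge1$, and say that elements of $R(\lambda d,\lambda e)$ have *level* $\lambda$.

Let $0\le c\le2$. Suppose that $f_1,\dots,f_c\in I(L)$ have level $\lambda$ and have independent gradients at some line of $L$. Choose a $c\times c$ minor $\Gamma$ of $\partial f/\partial z$ that is nonzero on that line, with $\Gamma=1$ if $c=0$. Put
$$L^\circ=\{\ell\in L:\Gamma|_\ell\ne0\}.$$
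Number the $z_i$ so that $\Gamma$ uses $z_1,\dots,z_c$. For $\ell\in L^\circ$ put $\zeta=z-z(\ell)$. The localization $R_\ell$ of $R$ at the prime $(\zeta_1,\dots,\zeta_4)$ has completion
$$k(t)[[\zeta]]=k(t)[[f_1,\dots,f_c,\zeta']],\qquad\zeta'=(\zeta_{c+1},\dots,\zeta_4).$$
Let $\operatorname{ord}_\ell g$ be the order of the image of $g$ in $k(t)[[\zeta']]$. The elements of infinite order form the prime ideal
$$\mathfrak q_\ell=R\cap(f_1,\dots,f_c)R_\ell,$$
which has height $c$.

**Lemma 6.** *Let $p\ge5$. Suppose that some $g\in I(L^\circ)$ of level $3\lambda$ lies outside $\mathfrak q_\ell$ for some $\ell\in L^\circ$. Then there is $f_{c+1}\in I(L)$ of level $22\lambda$ such that $f_1,\dots,f_{c+1}$ have independent gradients at some line of $L$.*

*Proof.* Write $\operatorname{ord}=\min_{\ell\in L^\circ}\operatorname{ord}_\ell$. Then $\mu=\operatorname{ord}g$ is finite and positive. Choose a power $q\ge\mu$ of $p$ and put $a=\lceil4q/\mu\rceil$, so that $4q\le a\mu<5q$. The polynomial
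$$G=(f_1\cdots f_c)^{q-1}g^a$$
has level $14q\lambda$. Since $k$ is perfect, there is a unique expansion $G=\sum_\omega G_\omega^q\,\omega$, where $\omega$ runs over the monomials in $t,y,u$ with all exponents below $q$. Each $G_\omega$ has level $14\lambda$.

At each $\ell\in L^\circ$, the inequality $a\mu\ge4q$ shows that $G$ lies in the ideal $(f_1^q,\dots,f_c^q,\zeta_{c+1}^q,\dots,\zeta_4^q)$ of the completion. Hence it lies in $(\zeta_1^q,\dots,\zeta_4^q)$. As $R=k[t][\zeta]$, we can write $G=\sum\zeta_i^qh_i$ with $h_i\in R$. Expanding each $h_i$ in the same way and using uniqueness gives $G_\omega\in(\zeta_1,\dots,\zeta_4)$. Thus $\operatorname{ord}G_\omega\ge1$ for every $\omega$.

Now take $\ell$ with $\operatorname{ord}_\ell g=\mu$. If every $G_\omega$ had order at least $5$ at $\ell$, then $G$ would lie in $(f_1^q,\dots,f_c^q)+(\zeta')^{5q}$. But the expansion of $G$ contains $(f_1\cdots f_c)^{q-1}$ times a monomial in $\zeta'$ of degree $a\mu<5q$. So some $h=G_\omega$ has $1\le\operatorname{ord}h\le4$.

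For $i>c$, the polynomial
$$\det\frac{\partial(f_1,\dots,f_c,h)}{\partial(z_1,\dots,z_c,z_i)}$$
is $\Gamma$ times the derivative of $h$ with respect to $\zeta_i$ in the coordinates $(f,\zeta')$. This operation raises the level by at most $2\lambda$ and lowers each $\operatorname{ord}_\ell$ by at most one. Since $\operatorname{ord}h<p$, a suitable $i$ lowers $\operatorname{ord}h$ by exactly one.

After at most three steps we have $h$ of level $20\lambda$ with $\operatorname{ord}h=1$. Take $f_{c+1}=\Gamma h$, which also vanishes on $L\setminus L^\circ$. ∎

Put $\Lambda=22^3$.

**Lemma 7.** *Let $d,e$ be positive integers less than $p/(2\Lambda)$, and let $L$ be finite and nonempty. Suppose that:*

1. *there is a nonzero $F\in I(L)\cap R(d,e)$;*
2. *each complex $\Phi$ dividing $F$ has at most $d^2e\gamma(\Phi)/12$ regular lines in $L$;*
3. *each plane contains at most $de/2$ lines of $L$.*

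*Then there are $f_1,f_2\in I(L)$ of level $\Lambda$ and $\ell\in L$ with $J_f|_\ell\ne0$.*

*Proof.* Suppose not. Start with $c=0$ and $\lambda=1$, and apply Lemma 6 as long as possible.

Suppose first that we reach three polynomials with independent gradients at a line $\ell$. Their $3\times4$ Jacobian matrix $(U\mid V)$ at $\ell$ has a one-dimensional kernel. All $2\times2$ minors of $U-\tau V$ vanish. Taking $\tau=0$ and $\tau=1$ gives nonzero kernel vectors $(\xi,0)$ and $(\xi',-\xi')$. These are independent, a contradiction.

So the process stops with $c\le2$ and $\lambda=22^c$, and
$$\text{every }g\in I(L^\circ)\text{ of level }3\lambda\text{ lies in }\mathfrak q_\ell\text{ for all }\ell\in L^\circ.\tag{2}$$
Applying (2) to $F$ shows that $c\ne0$. Applying it to the $\partial_tf_i$ shows, by the Leibniz rule, that $\partial_t\mathfrak q_\ell\subset\mathfrak q_\ell$.

*Case $c=1$.* Here $\mathfrak q_\ell=(\Phi_\ell)$ for an irreducible factor $\Phi_\ell$ of $F$. It divides $\partial_t\Phi_\ell$, which has smaller degree in $(t,y)$, so $\partial_t\Phi_\ell=0$. Since $d<p$, the polynomial $\Phi_\ell$ is a complex. The line $\ell$ is regular on it, because $\Phi_\ell$ and $f_1$ differ by a unit of $R_\ell$.

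Let $\gamma\le e$ be the sum of $\gamma(\Phi)$ over the distinct complexes obtained in this way. By (2), their product divides every element of $I(L^\circ)\cap R(d,e)$. Therefore
$$(d+1)|L^\circ|\ge\binom{d+3}3\left[\binom{e+2}2-\binom{e-\gamma+2}2\right]>(d+1)\frac{d^2e\gamma}{12}.$$
This contradicts hypothesis 2.

*Case $c=2$.* Fix $\ell\in L^\circ$ and put $\mathfrak q=\mathfrak q_\ell$. Its zero set $W$ is a three-dimensional component of $\{f_1=f_2=0\}$. We first show that $W$ parametrizes the lines of a plane.

The coefficients of $J_f$ lie in $I(L)$ and have level $2\lambda$, so they vanish on $W$. Over the function field $k(W)$, the kernel $T$ of $\partial f/\partial z$ has dimension two. For each $\tau\in k$ it contains a nonzero vector $(\xi_\tau,-\tau\xi_\tau)$. The linear relation among these vectors for $\tau=0,1,2$ forces $\xi_0,\xi_1,\xi_2$ to be parallel. Hence $T$ is spanned by $(\xi,0)$ and $(0,\xi)$ for a single $\xi$. Interchanging the two coordinates if necessary, write $\xi=(1,s)$.

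The $k$-derivations of $k(W)$ therefore have a basis $\partial_t,X,Y$, where
$$X(t,u,w)=(0,\xi,0),\qquad Y(t,u,w)=(0,0,\xi).$$
A derivation is determined by its values on $t,u_1,w_1$, so these three derivations commute. Applying their commutators to $u_2$ and $w_2$ gives $\partial_ts=Xs=Ys=0$.

It follows that the partial derivatives at $h=0$ of
$$f_i(t+h_0,\ u+h_1\xi,\ w+h_2\xi)\in k(W)[h_0,h_1,h_2]$$
are obtained by applying $\partial_t,X,Y$ to $f_i=0\in k(W)$. They all vanish. This polynomial has degree at most $\lambda(d+e)<p$ in each $h_j$, so it is zero.

Specialize to a general point of $W$. We obtain a three-dimensional affine subspace of $\{f_1=f_2=0\}$ through that point, and it must equal $W$. Thus
$$W=k\times(u_0+k\xi)\times(w_0+k\xi)$$
with constant $u_0,w_0,\xi$. Let $\alpha$ be a nonzero linear form killing $\xi$. Then $\mathfrak q=(\sigma_1,\sigma_2)$, where $\sigma_1=\alpha(y-w_0-tu_0)$ and $\sigma_2=\alpha(u-u_0)$.

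Write $f_i=g_{i1}\sigma_1+g_{i2}\sigma_2$ with $g_{ij}$ of level $\lambda$, and put $G=\det(g_{ij})$. Then $G$ vanishes on every line of $L$ outside the plane $\sigma_1=0$. Also $G\notin\mathfrak q$, since the gradients of $f_1,f_2$ are independent over $k(W)$.

The image of $R(d,e)$ in $R/\mathfrak q$ has dimension $\binom{d+2}2(e+1)>(d+1)de/2$. By hypothesis 3, some $g\in R(d,e)\setminus\mathfrak q$ vanishes on all lines of $L$ in the plane. Then $Gg\in I(L)\setminus\mathfrak q$ has level $3\lambda$, contradicting (2). ∎

### 2.4 Proof of Proposition 4

Put $\varepsilon=1/(7\Lambda)$, $e=\lfloor\varepsilon\sqrt\rho\rfloor$ and $d=\lceil4B/e\rceil$. The range of $\rho$ forces $\rho\le B\le p^2/C_0$. For $C_0$ large we thus have
$$1\le d,e<p/(2\Lambda),\qquad d/e\ll B/\rho .$$
Since $\dim R(d,e)>(d+1)d^2e^2/12>(d+1)n$, some nonzero $F\in R(d,e)$ vanishes on $L$.

*Decomposition.* As long as some complex $\Phi_i\in R(d,e)$ has $n_i>d^2e\gamma_i/12$ regular lines among those remaining, where $\gamma_i=\gamma(\Phi_i)$, remove those lines and call them $L_i$. Let $L_0$ be what is left. Put
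$$e_0=e,\qquad e_i=\lceil12n_i/(d^2\gamma_i)\rceil>e\quad(i\ge1).$$
Then
$$\sum_{i\ge1}\gamma_ie_i\le24n/d^2\le\tfrac32e^2.\tag{3}$$
By (1) and the hypersurface hypothesis, $n_i\le2p\gamma_iB$. Hence $e_i\le48pB/d^2\le3\varepsilon^2p<p/(2\Lambda)$ for $i\ge1$.

*Deletion.* Every nonempty subset of $L_i$ satisfies the hypotheses of Lemma 7 with parameters $(d,e_i)$, using $F$ if $i=0$ and $\Phi_i$ otherwise. By Lemma 5, we can delete the lines of $L_i$ one at a time so that each, when deleted, is $3\Lambda e_i$-dependent at no more than $2+6d/e$ points. Dependence is relative to the lines of $L_i$ still present.

Call the corresponding incidences *dependent* and all others *free*. There are at most $n(2+6d/e)$ dependent incidences.

*Free incidences.* Fix $x=(t_0,y_0)$. Consider the space of functions induced by polynomials of degree at most $3\Lambda e_i$ on the slopes of the surviving lines of $L_i$ through $x$. Each free incidence at $x$ lowers its dimension by one. For $i=0$ the initial dimension is at most $(3\Lambda e+1)^2\le16\Lambda^2e^2$.

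For $i\ge1$ the slopes satisfy $\Phi_i(u,y_0-t_0u)=0$, an equation of degree at most $\gamma_i$. If this equation is nontrivial, the initial dimension is at most $\gamma_i(3\Lambda e_i+1)\le4\Lambda\gamma_ie_i$.

If the equation is trivial, then $\partial_u\Phi_i-t_0\partial_w\Phi_i$ vanishes at every line of $L_i$ through $x$. On a regular line this happens for at most one $t_0$. So this case accounts for at most $n$ incidences in total.

Apart from those, (3) shows that each point has at most $16\Lambda^2e^2+6\Lambda e^2\le\rho/2$ free incidences. Therefore
$$\tfrac12\sum_{r(x)\ge\rho}r(x)\le n(3+6d/e)\ll nB/\rho.\qquad∎$$

## 3. Rational lines on a surface

**Proposition 8.** *Let $Z\subset\mathbb P^3$ be an irreducible surface of degree $D$, and let $L_Z\subset\mathbb F_p^4$ be the set of rational lines $y=w+tu$ contained in $Z$. Then either $|L_Z|\ll D(D+p)$, or $L_Z$ lies on an irreducible surface $\Sigma\subset\mathcal D$ of degree at most $11D$.*

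*Proof.* We may assume that $L_Z\ne\emptyset$ and, since $|L_Z|\le p^4$, that $D\le p^2$. Let $F(x_0,\dots,x_3)$ define $Z$, and put $\Theta=\sum x_i^p\,\partial/\partial x_i$.

A rational line is stable under Frobenius, so $\Theta F$ vanishes on every rational line in $Z$. If $F\nmid\Theta F$, Bézout's theorem gives $|L_Z|\le D(D+p-1)$. Assume then that $\Theta F=GF$, where $G$ is zero or a form of degree $p-1$.

**Step 1: a congruence.** Let $\Pi=\mathbb P^3(\mathbb F_p)$, which has $(p+1)(p^2+1)$ points. Let $\mu_x\ge0$ be the multiplicity of $Z$ at $x\in\Pi$. By Euler's identity,
$$\sum_i(x_i^p-x_i)\frac{\partial F}{\partial x_i}=(G-D)F .$$
Comparing lowest-order terms at a rational representative of $x$ gives $\mu_x=D-G(x)$ in $k$.

A binary form of degree $p-1$ sums to zero over $\mathbb F_p^2$. So $G$ sums to zero over the $p+1$ rational points of any rational projective line $\ell$. Consequently
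$$j(\ell)=\frac1p\Big(D-\sum_{x\in\ell\cap\Pi}\mu_x\Big)\quad\text{is an integer.}$$
Let $\eta$ be the mean of $j$ over all rational projective lines, let $\bar\mu$ be the mean of $\mu$ over $\Pi$, and put $\kappa=D/(p+1)$. Then $\bar\mu=\kappa-p\eta/(p+1)$.

**Step 2: if $\eta\ge1/2$, then $|L_Z|\ll D^2$.** In this case $0\le\bar\mu\le\kappa-1/3$. Put $h=\lceil100\kappa\rceil\ge34$. Forms of degree $h(p+1)-1$, taken modulo $F$, make up a space of dimension
$$\sum_{i=h(p+1)-D}^{h(p+1)-1}\binom{i+2}2\ \ge\ (p+1)^3\int_{h-\kappa}^h\frac{s^2}2\,ds .$$
Let $\mathfrak m_x$ be the maximal ideal at $x$. Requiring a form to lie locally in $(F)+\mathfrak m_x^h$ imposes at most
$$\sum_{i=\max(0,h-\mu_x)}^{h-1}\binom{i+2}2\ \le\ \int_{h+1-\mu_x}^{h+1}\frac{\max(s,0)^2}2\,ds$$
conditions. The right side is increasing and concave in $\mu_x$. So the total over $\Pi$ is at most $(p+1)^3\int_{h+4/3-\kappa}^{h+1}s^2/2\,ds$. This is less than the dimension, because $\frac43(h-\kappa)^2>(h+1)^2$.

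We obtain a form of degree $h(p+1)-1\ll D$ that is not divisible by $F$. On each rational line in $Z$ it has at least $h(p+1)$ zeros counted with multiplicity, so it vanishes there. Bézout's theorem gives $|L_Z|\ll D^2$.

**Step 3: if $\eta<1/2$, then $\eta\le8D/p^2$.** We may assume $\eta\ge0$, so that $\kappa-1/2\le\bar\mu\le\kappa$.

Some partial derivative $F'$ of $F$ is nonzero. The intersection cycle of $F$ and $F'$ has degree $D(D-1)$, and it has multiplicity at least $\mu_x(\mu_x-1)$ at $x$.

On an irreducible curve of degree $\delta$, the multiplicities of the points of $\Pi$ sum to at most $(p+1)\delta$. To see this, choose a ratio $x_i/x_j$ that is nonconstant on the curve, and intersect with the $p+1$ rational planes $\alpha x_i+\beta x_j=0$.

Hence the mean of $\mu(\mu-1)$ is at most $D^2/(p^2+1)\le\kappa^2+2\kappa$, where we used $\kappa\le p$. It follows that
$$\operatorname{Var}\mu\le\bar\mu+2\kappa+\kappa^2-\bar\mu^2\le4\kappa .$$
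Two distinct random points on a random rational line form a uniformly random pair of distinct points of $\Pi$. The values of $\mu$ at such a pair have nonpositive covariance. Therefore
$$\operatorname{Var}j\le\frac{p+1}{p^2}\operatorname{Var}\mu\le\frac{4D}{p^2}.$$
Since $j$ is an integer, $j^2\ge j$, and so $\eta(1-\eta)\le\operatorname{Var}j$. This proves the claim. As $\sum\mu_x=(p^2+1)(D-p\eta)$, we get
$$D(p+1)^2-\sum_{x\in\Pi}\mu_x\le11pD.\tag{4}$$

**Step 4: construction of $\Sigma$ when (4) holds.** Let $\psi$ send $x\notin\Pi$ to the line through $x$ and $x^p$. In Plücker coordinates, $\psi$ is given by the six forms $x_i^px_j-x_ix_j^p$. They have degree $p+1$ and common zero set $\Pi$. In our affine coordinates,
$$u=\frac{y^p-y}{t^p-t},\qquad w=y-tu .$$
Let $\Sigma\subset k^4$ be the closure of the image of the affine part of $Z$ where $t^p\ne t$. It is irreducible and contains $L_Z$. It lies in $\mathcal D$, since $w^p-w=-t^p(u^p-u)$.

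A nonrational line meets its Frobenius conjugate in at most one point, so it has at most one preimage under $\psi$. Thus $\psi$ is injective off the union of the rational lines, and $\Sigma$ is a surface.

Because $F\mid\Theta F$, the derivation $(t^p-t)\partial_t+(y^p-y)\cdot\partial_y$ of $k[t,y]$ descends to $k(Z)$. It is nonzero on $t$, and it kills $u$ and $w$. So $k(Z)/k(\Sigma)$ is inseparable and has degree at least $p$.

Let $\bar\Sigma$ be the closure of $\Sigma$ in Plücker space. Since $\Sigma$ is obtained from it by linear projection, $\deg\Sigma\le\deg\bar\Sigma$. Intersect $Z$ with the pullbacks under $\psi$ of two general hyperplanes. The intersection is finite and has total multiplicity $D(p+1)^2$. Each $x\in\Pi$ contributes at least $\mu_x$. The remaining points contribute $[k(Z):k(\Sigma)]\deg\bar\Sigma$. By (4), $p\deg\Sigma\le11pD$. ∎

## 4. Proof of Theorem 3

In this section constants may depend on $A$.

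**Rich points.** This paragraph and the next use (H) but not $N\ge p$. The lines in a rational plane form an affine $2$-plane inside $\mathcal D$, and so do the lines through a rational point. A plane or point incident to two lines of $L$ is rational. So every plane and every point is incident to at most $AN$ lines of $L$.

The hypersurface $\mathcal D$ has degree $2p$ and is irreducible. Indeed, its equation is primitive as a polynomial in $w_2$, and it is an Artin–Schreier equation $w_2^p-w_2=\phi$ in which $\phi$ has a simple pole along $u_1=0$. By Bézout's theorem and (H), an irreducible hypersurface of degree $\delta<2p$ therefore contains at most $2p\delta AN$ elements of $L$. Proposition 4 applies with $B=2AN$. Summing over dyadic $\rho$ gives
$$\sum_{r(x)\ge\rho_0}r(x)^2\ll N^3\log (2N),\qquad\rho_0=C_0\Big(1+\frac{4A^2N^2}{p^2}\Big).\tag{5}$$

**The remaining points.** Now use $N\ge p$. We have:
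$$\text{a nonzero polynomial of degree }D\text{ in }k[t,y]\text{ vanishes on }O(DN)\text{ lines of }L.\tag{6}$$
This is trivial for $D>N$. Otherwise, apply Proposition 8 and (H) to each irreducible factor.

Let $f:\mathbb F_p^3\to[-1,1]$. Write $\mathbb E$ for the mean over $\mathbb F_p^3$, and $f_\ell$ for the mean of $f$ on $\ell$. Given a real $e\ge1$, prescribe multiplicity $m_x=\lceil e(1+f(x))\rceil$ at each $x$. This imposes at most $\sum_x(m_x+1)^3/6$ linear conditions. So some nonzero polynomial with at least these multiplicities has degree
$$D\le\Big(\sum_x(m_x+1)^3\Big)^{1/3}\le p\Big(e\big(\mathbb E(1+f)^3\big)^{1/3}+2\Big).$$
In particular $D\le4pe$. Since $\mathbb E(1+f)^3\le1+3\mathbb Ef+4\mathbb Ef^2$, concavity of the cube root also gives
$$D\le pe\,(1+\mathbb Ef+2\mathbb Ef^2+2/e).$$

The polynomial has at least $pe(1+f_\ell)$ zeros on $\ell$, counted with multiplicity. So it vanishes on every line with $f_\ell-\mathbb Ef-2\mathbb Ef^2>2/e$. Taking $e=2/s$ and using (6), we get
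$$\#\{\ell\in L:f_\ell-\mathbb Ef-2\mathbb Ef^2>s\}\ll\min(N^2,pN/s)\qquad(0<s\le2).$$
Integrate in $s$ and multiply by $p$. With $K=N^2/p^2\ge1$, the result is
$$\sum_xf(x)(r(x)-K)\le2K\sum_xf(x)^2+O(p^2N\log N).\tag{7}$$

Choose a constant $C_1\ge4$ with $C_1K\ge\rho_0$. Take $f=(r-K)/(C_1K)$ where $r<C_1K$, and $f=0$ elsewhere. The first term on the right of (7) is then at most half of the left side. Hence
$$\sum_{r(x)<C_1K}(r(x)-K)^2\ll Kp^2N\log N=N^3\log N .$$
Together with (5), this proves Theorem 3. ∎

## 5. Proof of Theorem 2

We use the lines of Elekes–Sharir and Guth–Katz [ES, GK]. Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form with $\langle v,v\rangle=Q(v)$. Define $\Omega\in GL_2(\mathbb F_p)$ by $\det(\Omega v,v')=\langle v,v'\rangle$. To a pair $(a,b)$ associate the line
$$(u,w)=(\Omega(b-a),\ a+b).$$
This is a rational linear change of coordinates on $k^4$, under which $\det(u,w)=Q(b)-Q(a)$. Let $L$ correspond to $P\times P$.

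We have $Q(a-a')=Q(b-b')$ exactly when the lines $(a,b)$ and $(a',b')$ have the same slope or meet. At most $N^3$ ordered pairs have the same slope. Thus
$$\sum_s\nu(s)^2\le N^3+\sum_xr(x)(r(x)-1).\tag{8}$$

We claim that (H) holds with $A=3$. In the present coordinates $\mathcal D$ is given by $Q(a^p-a)=Q(b^p-b)$. Let $\Sigma\subset\mathcal D$ be an irreducible surface of degree $\delta$. For $a\in P$, the fibre $\Sigma_a$ lies in the curve $Q(b^p-b)=0$. It has at most $\delta$ isolated points, so isolated points contribute at most $\delta N$ to $|L\cap\Sigma|$. It remains to count points on one-dimensional components of fibres.

*$Q$ is not split.* Factor $Q(b)=c\,b_1b_2$, where $b_1,b_2$ are conjugate linear forms over $\mathbb F_{p^2}$. Then
$$Q(b^p-b)=c\,(b_2^p-b_1)(b_1^p-b_2).$$
Both factors are irreducible and vanish on all of $\mathbb F_p^2$. So a one-dimensional fibre contains $p^2$ rational points. Since $\Sigma$ has at most $\delta p^2$ rational points, there are at most $\delta$ such fibres. They contribute at most $\delta N$.

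*$Q$ is split.* Write $Q(b)=b_1b_2$ in rational coordinates. The components in question are lines $\{a\}\times\{b_i=\beta\}$ with $\beta\in\mathbb F_p$.

Suppose that $\Sigma$ lies in one of the hyperplanes $b_i=\beta$. Then $Q(a^p-a)=0$ on $\Sigma$. So $\Sigma$ is a product of two isotropic lines, and it contains at most $N$ elements of $L$.

Otherwise each hyperplane $b_i=\beta$ meets $\Sigma$ in a curve containing at most $\delta$ of these lines. They contribute at most $\delta|P\cap\{b_i=\beta\}|$. Summing over $i$ and $\beta$ gives $2\delta N$. This proves the claim.

If $N\ge p$, Theorem 3 and the identity $\sum r(x)=pN^2$ give $\sum r(x)^2=N^4/p+O(N^3\log N)$. Now (8) proves Theorem 2.

If $N<p$, then $\rho_0=O(1)$ in (5). So it suffices to show that $O(N^3)$ points have $r(x)\ge2$. The lines on an irreducible quadric form at most two irreducible curves of degree at most two in $k^4$. Each such curve either lies in one fibre $\{a\}\times k^2$ or meets every fibre in at most two points, so it contains at most $2N$ elements of $L$. Every plane contains at most $3N$ lines of $L$. Kollár's theorem applies with $c=3$. ∎

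## 6. Proof of Theorem 1

### 6.1 The plane

Let $|P|=N$. Each missing distance contributes $N^4/p^2$ to the sum in Theorem 2. So under the hypothesis of that theorem,
$$|\mathbb F_p\setminus\Delta(P)|\ll p^2\log p/N.\tag{9}$$
This settles the nonsplit case.

Now let $Q=x_1x_2$. We may assume that $N\ge Cp\log^2p$ with $C$ large. Call an isotropic line *heavy* if it contains more than $\sqrt{N/2}$ points of $P$. If at least $N/2$ points lie on no heavy line, apply (9) to those points.

Otherwise we may assume that at least $N/4$ points lie on heavy vertical lines. Let these lines contain $M_1\ge M_2\ge\cdots$ points. There are at most $p$ of them, so some index $T$ has $TM_T\gg N/\log p$. Put $M=M_T$, and keep $M$ points on each of the first $T$ lines. This gives
$$P'=\bigcup_{\alpha\in X}\{\alpha\}\times Y_\alpha,\qquad|X|=T,\quad|Y_\alpha|=M .$$
With $N'=TM$, we have $N'/p\le T<2M$ and $M^2\ge p$.

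For a Cartesian $h\times h$ grid $\mathcal G$ and $g\in\mathcal G$, let $s_g(t)$ count the other grid points on the line of slope $t$ through $g$. Put $s_g^+(t)=\max(0,s_g(t)-4h^2/p)$. Then
$$\sum_{g\in\mathcal G}\sum_{t\in\mathbb F_p}s_g^+(t)^2\ll h^4\log p.\tag{10}$$
Indeed, no line has more than $h$ grid points. For $\max(2,4h^2/p)\le j\le h$, only $O(h^4/j^3)$ lines have at least $j$ grid points. This is trivial for $j<4$, and otherwise follows from Lewko's theorem. A line with $j$ points contributes at most $j^3$, and dyadic summation gives (10).

For $g=(\alpha,\beta)\in X^2$ put
$$R_g(t,c)=\#\{(z,y)\in Y_\beta\times Y_\alpha:y-tz=c\},\qquad v_g(t)=\sum_c\Big(R_g(t,c)-\frac{M^2}p\Big)^2 .$$
Two distinct points determine at most one slope, so $\sum_tv_g(t)\le pM^2$. Also
$$v_g(t)\le\sum_cR_g(t,c)^2\le\frac{5M^4}p+\sum_{g'\in Y_\beta\times Y_\alpha}s^+_{g'}(t).$$
If $0\le v\le a+b$, then $v^2\le2av+b^2$. Using this, Cauchy–Schwarz and (10), we obtain
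$$\sum_tv_g(t)^2\ll M^6\log p.\tag{11}$$

Let $\mathcal E$ count the solutions of
$$(\alpha-\alpha')(y-y')=(\beta-\beta')(z-z')\ne0$$
with $(\alpha,y),(\alpha',y'),(\beta,z),(\beta',z')\in P'$. Fix $g=(\alpha,\beta)$ and $g'=(\alpha',\beta')$, and let $t$ be the slope between them. The equation becomes $y-tz=y'-tz'$. Its number of solutions is at most
$$\sum_cR_g(t,c)R_{g'}(t,c)\le\frac{M^4}p+\frac{v_g(t)+v_{g'}(t)}2 .$$
Sum over $g$ and $g'$, and use $s_g\le4T^2/p+s_g^+$ in the grid $X^2$. By (10), (11) and Cauchy–Schwarz,
$$\mathcal E-\frac{N'^4}p\le\sum_{g\in X^2}\sum_ts_g(t)v_g(t)\ll T^4M^2+T^3M^3\log p\ll N'^3\log p .$$

At least $T(T-1)M(M-1)\ge N'^2(1-3p/N')$ ordered pairs in $P'$ have nonzero distance. By Cauchy–Schwarz,
$$|\Delta(P)|\ge\frac{N'^4(1-3p/N')^2}{\mathcal E}\ge p-O\Big(\frac{p^2\log p}{N'}\Big).$$
Since $N'\gg N/\log p$, this proves Theorem 1 for $m=1$.

### 6.2 Higher dimensions

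The reduction to the plane is due to [PSX]. We include a proof. Let $m\ge2$.

For $c\ne0$, convolution with $\exp(2\pi i\,cQ(x)/p)$ has operator norm $p^m$ on $\ell^2(\mathbb F_p^{2m})$, by the Gauss sum formula. Hence for every $s$,
$$\Big|\#\{(a,b)\in E^2:Q(a-b)=s\}-\frac{|E|^2}p\Big|\le p^m|E| .$$
If $|E|>p^{m+1}$, every distance occurs. Otherwise at most $2p^m|E|$ pairs have distance zero.

Choose uniformly a totally isotropic subspace $V$ of dimension $m-1$. There are at least $\frac23p^{2m-1}$ nonzero isotropic vectors, and the orthogonal group permutes them transitively by Witt's theorem. So each lies in $V$ with probability at most $\frac32p^{-m}$. For some $V$, therefore, at most $4|E|$ pairs of points of $E$ have their difference in $V$. By Cauchy–Schwarz, $E$ meets at least $|E|/4$ cosets of $V$.

One of the $p^{m-1}$ cosets of $V^\perp$ contains at least $|E|/(4p^{m-1})$ of these cosets. After translation, they form a subset $P$ of the plane $V^\perp/V$. The form $Q$ induces a nondegenerate form on this plane, which is split exactly when $Q$ is. We have $\Delta(P)\subset\Delta(E)$, and the planar case applied to $P$ proves Theorem 1. ∎
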